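\documentclass{amsart}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{{\bf R}}
\def\Hn{{\bf H}^n}
\def\e{\varepsilon}
\def\E{\mathcal{E}}
\def\H{\mathcal{H}}
\def\P{\mathcal{P}}
\def\la{\langle}
\def\ra{\rangle}
\def\ov{\overline}

\begin{document}

\title[Classification of global solutions]
{Classification of global solutions to superconformal semilinear wave equations with variable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotic behavior of all global solutions to $u_{tt}-\Delta_gu=|u|^p$ in $\R^n$, $n\ge3$, with compactly supported data, when $p$ lies between the conformal and the energy critical exponents. The perturbation of the Laplacian decays exponentially and is nonincreasing along rays from the origin; it may be zero. No smallness, sign or symmetry is required of the data. Every solution either blows up, or disperses, or converges to a Lorentz transform of one universal self-similar solution. For constant coefficients and $n\le6$ we show that the third behavior occurs and that it separates the other two. The proof turns the equation into a damped Klein--Gordon equation on hyperbolic space, and uses the attraction between ground states to obtain a one-sided gradient inequality which excludes sums of several self-similar waves.
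\end{abstract}
\maketitle

\section{Introduction}

We study large real solutions to the Cauchy problem of Strauss' conjecture~\cite{St81},
\begin{equation}\label{ivp}
\left\{\begin{array}{ll}
u_{tt}-\Delta_gu=|u|^p, & x\in\R^n,\quad t>0,\\
(u,u_t)|_{t=0}=(u_0,u_1), & x\in\R^n,
\end{array}\right.
\end{equation}
with compactly supported data. Here $\Delta_g=\sum_{i,j}\partial_{x_i}g_{ij}(x)\partial_{x_j}$, and $g$ is a smooth symmetric matrix such that, for some $\beta>0$,
\begin{eqnarray}
\label{g1}
|g(x)-I|+|\nabla g(x)|&=&O(e^{-\beta|x|}),\\
\label{g2}
(x\cdot\nabla)g(x)&\le&0\quad\hbox{in the sense of quadratic forms}.
\end{eqnarray}
These conditions imply $g\ge I$ and allow $g=I$. A \emph{solution} on $[0,T)$ is a weak solution with
\begin{equation}\label{class}
(u,u_t)\in C([0,T),H^1\times L^2),\qquad u\in L^p_{\rm loc}([0,T),L^{2p}),
\end{equation}
and, for some $R>0$,
\begin{equation}\label{support}
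{\rm supp}\,u\subset\{|x|\le t+R\}.
\end{equation}
The problem is to list all the ways in which such a solution can behave.

For small data the answer is governed by the positive root $p_0(n)$ of $(n-1)p^2-(n+1)p-2=0$. When $g=I$, blow-up for $p\le p_0(n)$ and global existence for $p>p_0(n)$ go back to John~\cite{J79} in three dimensions. In high dimensions the blow-up part is due to Sideris~\cite{Si84}, Yordanov \& Zhang~\cite{YZ06} and Zhou~\cite{Z07}, and the existence part to Georgiev, Lindblad \& Sogge~\cite{GLS97} and Tataru~\cite{Ta01}. Wakasa \& Yordanov~\cite{WY19} proved blow-up at $p=p_0(n)$, with a lifespan bound, for nonnegative data and all elliptic $g$ satisfying (\ref{g1}). See Liu \& Wang~\cite{LW19}, Metcalfe \& Wang~\cite{MW17} and Adamson, Metcalfe \& Wang~\cite{AMW26} for further perturbations.

When $p>p_0(n)$, small solutions are global, while large ones may blow up. Much less is known about what lies in between. For the heat equation above Fujita's exponent, Kavian~\cite{Kav87} and Kawanago~\cite{Kaw96} showed that the borderline behavior of positive solutions is self-similar. For the cubic wave equation in $\R^3$, Bizo\'n \& Zengino\u{g}lu~\cite{BZ09} found a self-similar threshold numerically. Donninger \& Zengino\u{g}lu~\cite{DZ14} and Duyckaerts \& Negro~\cite{DN24} constructed solutions with this behavior.

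General results on large solutions of focusing wave equations have mostly concerned the energy critical power, where solutions bounded in the energy space resolve into solitons along a sequence of times~\cite{DJKM17}. For smaller powers, Shen~\cite{Sh13} and Duyckaerts \& Yang~\cite{DY18} proved in $\R^3$ that radial solutions scatter if a critical norm stays bounded. To our knowledge, the global solutions which do not scatter have not been classified for any of these powers.

This paper gives the classification in the range
\begin{equation}\label{range}
n\ge3,\qquad 1+\frac4{n-1}<p<1+\frac4{n-2}.
\end{equation}
Set
\[
\alpha=\frac2{p-1},\qquad\delta=\frac{n-1}2-\alpha>0.
\]
We identify the hyperbolic space $\Hn$ with $\R^n$ through $y\mapsto(\la y\ra,y)$, where $\la y\ra=(1+|y|^2)^{1/2}$, and put
\[
A=-\Delta_{\Hn}-\frac{(n-1)^2}4+\delta^2.
\]
By Mancini \& Sandeep~\cite{MS08}, the positive solutions of $AQ=Q^p$ in $H^1(\Hn)$ are the translates $Q_a$, $a\in\Hn$, of one radial function $Q=Q_0$. Each of them gives a self-similar solution of $u_{tt}-\Delta u=u^p$ in the cone $|x|<t$:
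\[
\Phi_a(t,x)=(t^2-|x|^2)^{-\alpha/2}\,Q_a\Big(\frac x{\sqrt{t^2-|x|^2}}\Big).
\]
It is a Lorentz transform of $\Phi_0$ moving with velocity $a/\la a\ra$. Its decay $t^{-\alpha}$ is slower than the decay $t^{-(n-1)/2}$ of free waves.

\begin{thm}\label{thm:main}
Assume (\ref{g1}), (\ref{g2}) and (\ref{range}). Let $u$ be a solution of (\ref{ivp}) on $[0,\infty)$, and define
\begin{equation}\label{defw}
w(s,y)=e^{\alpha s}\,u(e^s\la y\ra-R-1,\ e^sy).
\end{equation}
Then there exist $w_\infty$, equal to $0$ or to some $Q_a$, and constants $C,\eta>0$ such that
\begin{equation}\label{conv}
\|w(s)-w_\infty\|_{H^1(\Hn)}+\|w_s(s)\|_{L^2(\Hn)}\le Ce^{-\eta s}
\end{equation}
for all large $s$. In particular, $\lambda^\alpha u(\lambda t,\lambda x)$ converges in $L^2_{\rm loc}(\{|x|<t\})$, as $\lambda\to\infty$, to $0$ or to $\Phi_a$, respectively.
\end{thm}

We call $u$ and its data \emph{dispersive} if $w_\infty=0$, and \emph{asymptotically self-similar} if $w_\infty=Q_a$. By the last assertion of the theorem, this does not depend on the choice of $R$. If there is no global solution, we say that $u$ \emph{blows up}.

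The second result describes how the three types fit together. Let $X_R$ be the space of data in $H^1\times L^2$ supported in $\{|x|\le R\}$, and let $\bar p=(n+1)(p-1)/2$.

\begin{thm}\label{thm:thr}
Let $g=I$, $3\le n\le6$, and assume (\ref{range}).

(i) A global solution is dispersive if and only if it belongs to $L^{\bar p}([0,\infty)\times\R^n)$. The dispersive data form an open subset of $X_R$.

(ii) For every $a\in\Hn$ there are compactly supported data with $w_\infty=Q_a$.

(iii) Let $(u_0,u_1)\in X_R$ be asymptotically self-similar. There is a Lipschitz function $\Theta$ on a neighborhood of $(u_0,u_1)$ in $X_R$, such that the solution is dispersive if $\Theta<0$, is asymptotically self-similar if $\Theta=0$, and blows up if $\Theta>0$. For some $R'\ge R$, the pair $(u_0,u_1)$ is a limit in $X_{R'}$ both of dispersive data and of data which blow up.

(iv) Let $n=3$, and let $0\le u_1\in L^2$ be nontrivial and compactly supported. There is $\e^*\in(0,\infty)$ such that the solution with data $(0,\e u_1)$ is dispersive for $0<\e<\e^*$, is not dispersive for $\e=\e^*$, and blows up for $\e>\e^*$.
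\end{thm}

\begin{rem}
For $n\le6$, (\ref{class}) is the usual class in which Strichartz estimates give local well-posedness for all data in $H^1\times L^2$; see Section~6. In any dimension it contains the solutions which are locally bounded in $H^2\times H^1$. Condition (\ref{support}) expresses the finite speed of propagation, as in~\cite{WY19}. The finiteness of the scale invariant $L^{\bar p}$ norm is the standard criterion for scattering~\cite{LS95}.
\end{rem}

\begin{rem}
We do not treat $n=2$ or $p_0(n)<p\le1+4/(n-1)$. We also do not prove that the data which blow up form an open set, so in (iv) we cannot exclude blow-up at $\e=\e^*$.
\end{rem}

Our starting point is that (\ref{defw}) transforms the equation with $g=I$ into
\begin{equation}\label{dkg}
w_{ss}+2\delta w_s+Aw=|w|^p\quad\hbox{on }\Hn.
\end{equation}
Hyperbolic coordinates were applied to Strauss' conjecture in~\cite{Ta01} and to defocusing equations in~\cite{SS16}. With the self-similar normalization, the lower bound in (\ref{range}) says exactly that the damping is positive. The energy of (\ref{dkg}) is then a forward analog of the Lyapunov functional used for blow-up by Antonini \& Merle~\cite{AM01} and Merle \& Zaag~\cite{MZ03}. Condition (\ref{g2}) keeps it almost monotone when $g\ne I$.

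We are guided by the work on damped Klein--Gordon equations in $\R^n$ of Feireisl~\cite{Fe98} and Burq, Raugel \& Schlag~\cite{BRS17}. The main obstacle is that $w$ could split into several ground states drifting apart. In $\R^n$ this is known to require both signs~\cite{CMYZ21,CD24}. We rule it out by a one-sided inequality of \L ojasiewicz type, which holds near every sum of ground states. We apply it to time averages of $w$, through a difference inequality in the manner of Nakao~\cite{Na78}.

Section~2 contains the gradient inequality. In Section~3 we change variables and find the monotone energy. Section~4 gives the estimates for time averages, and Section~5 completes the proof of Theorem~\ref{thm:main}. Theorem~\ref{thm:thr} is proved in Section~6.

\section{Elliptic equation on hyperbolic space}

Unless another domain is indicated, integrals are taken over $\Hn$ with the Riemannian measure $d\mu$. We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the norm and product of $L^2(\Hn)$, and $\|\cdot\|_q$ for the norm of $L^q(\Hn)$.

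Since $-\Delta_{\Hn}\ge(n-1)^2/4$, we have $A\ge\delta^2$, and $\|v\|_A=\la Av,v\ra^{1/2}$ is an equivalent norm on $H^1(\Hn)$. Its dual norm is denoted by $\|\cdot\|_*$. By Sobolev's inequality and (\ref{range}), there is $\vartheta\in(0,1)$ such that
\begin{equation}\label{GN}
\|v\|_{p+1}\le C\|v\|^\vartheta\|v\|_A^{1-\vartheta}.
\end{equation}
Let
\[
G(v)=\frac{|v|^pv}{p+1},\qquad E(v)=\frac12\|v\|_A^2-\int G(v),\qquad E'(v)=Av-|v|^p.
\]
The functional $E$ is $C^2$ on $H^1$, and $E''$ is bounded and uniformly continuous on bounded sets.

We use two known results. Both hold for $-\Delta_{\Hn}-\lambda$ whenever $\lambda<(n-1)^2/4$, $n\ge3$ and $1<p<(n+2)/(n-2)$.

\begin{lem}\label{lem:Q}
(i) {\rm(Mancini \& Sandeep \cite{MS08})} The equation $AQ=Q^p$ has a positive solution in $H^1(\Hn)$, unique up to isometries. It is radial about a point, smooth and exponentially decaying, and it minimizes $\|v\|_A/\|v\|_{p+1}$.

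(ii) {\rm(Ganguly \& Sandeep \cite{GS15})} The kernel of $L=A-pQ^{p-1}$ in $H^1(\Hn)$ is the $n$-dimensional tangent space of $\{Q_a\}$ at $Q$.
\end{lem}

Put $d=E(Q)=\frac{p-1}{2(p+1)}\|Q\|_A^2$. Pairing $E'(v)$ with the negative part $v^-$ gives
\begin{equation}\label{neg}
\|v^-\|_A\le\|E'(v)\|_*.
\end{equation}
Together with the strong maximum principle, this shows that the only critical points of $E$ are $0$ and the $Q_a$.

\begin{lem}\label{lem:PS}
Let $v_j$ be bounded in $H^1$ and $\|E'(v_j)\|_*\to0$. Along a subsequence, there are $m\ge0$ and points $a_j^1,\dots,a_j^m$, whose mutual distances tend to infinity, such that
\[
\Big\|v_j-\sum_{i=1}^mQ_{a_j^i}\Big\|_A\to0,\qquad E(v_j)\to md.
\]
\end{lem}
\begin{proof}
By (\ref{neg}) we may replace $v_j$ by $v_j^+$. This is a Palais--Smale sequence for $\frac12\|v\|_A^2-\frac1{p+1}\|v\|_{p+1}^{p+1}$. The decomposition of Bhakta \& Sandeep~\cite{BS12} writes such a sequence, up to $o(1)$ in $H^1$, as a finite sum of mutually diverging isometric images of nontrivial critical points. These critical points are weak limits of isometric images of $v_j^+$. Hence they are nonnegative, and Lemma~\ref{lem:Q} identifies them.
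\end{proof}

The next lemma says that ground states attract each other. Inequalities of this kind are familiar from variational problems~\cite{BL90}.

\begin{lem}\label{lem:sum}
Let $U=Q_{a^1}+\dots+Q_{a^m}$ and $q=\sum_{i\ne l}\int Q_{a^i}^pQ_{a^l}$. Then
\[
E(U)\le md-\frac{p-1}{2(p+1)}\,q,\qquad\|E'(U)\|_*^2\le C_m\,q^{2p/(p+1)}.
\]
\end{lem}
\begin{proof}
Write $f_i=Q_{a^i}$ and $b_i=U-f_i$. Since $Af_i=f_i^p$, we have $\|U\|_A^2=m\|Q\|_A^2+q$. By convexity,
\[
U^{p+1}=\sum_if_i(f_i+b_i)^p\ge\sum_if_i^{p+1}+p\sum_if_i^pb_i.
\]
Thus $E(U)\le md+(\frac12-\frac p{p+1})q$, which is the first estimate.

Next, $-E'(U)=U^p-\sum_lf_l^p\ge0$. At a point where $f_i$ is the largest summand, $b_i\le mf_i$ and
\[
|E'(U)|^{(p+1)/p}\le C(f_i^{p-1}b_i)^{(p+1)/p}\le Cf_i^pb_i.
\]
We integrate and use the embedding $L^{(p+1)/p}\subset H^{-1}$.
\end{proof}

The main result of this section is the following one-sided inequality.

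\begin{prop}\label{prop:loj}
For every $c\in\R$ and $M>0$ there are $\eta,C>0$ such that
\begin{equation}\label{loj}
E(v)-c\le C\|E'(v)\|_*^2
\end{equation}
whenever $\|v\|_A\le M$ and $|E(v)-c|+\|E'(v)\|_*\le\eta$.
\end{prop}
\begin{proof}
Otherwise there is a bounded sequence with $E(v_j)\to c$, $\|E'(v_j)\|_*\to0$ and $E(v_j)-c>j\|E'(v_j)\|_*^2$. We apply Lemma~\ref{lem:PS}, so that $c=md$.

Replace the centers $a_j^i$ by points in the closed unit balls around them which minimize the norm $\|r_j\|_A$, where
\[
r_j=v_j-U_j,\qquad U_j=\sum_iQ_{a_j^i}.
\]
Then $\|r_j\|_A\to0$. The summands are asymptotically orthogonal, so the centers have moved by $o(1)$ and the minimum is interior. Hence $r_j$ is $A$-orthogonal to the tangent space of $\{Q_a\}$ at each $Q_{a_j^i}$. If $m=0$, then $U_j=0$ and there is no condition.

We claim that $\|r_j\|_A\le C\|E''(U_j)r_j\|_*$ for large $j$. If not, along a subsequence, $\tilde r_j=r_j/\|r_j\|_A$ satisfies $E''(U_j)\tilde r_j\to0$. Move $a_j^i$ to the origin by an isometry. Any weak limit of $\tilde r_j$ then lies in the kernel of $L$ and is orthogonal to it, by Lemma~\ref{lem:Q}(ii). So it vanishes. By local compactness and the decay of $Q$,
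\[
\int U_j^{p-1}\tilde r_j^2\le C\sum_i\int Q_{a_j^i}^{p-1}\tilde r_j^2\to0.
\]
Therefore $1=\la E''(U_j)\tilde r_j,\tilde r_j\ra+o(1)\to0$, which is absurd.

Since $E'(v_j)=E'(U_j)+E''(U_j)r_j+o(\|r_j\|_A)$, the claim gives
\[
\|r_j\|_A\le C\|E'(v_j)\|_*+C\|E'(U_j)\|_*.
\]
Let $q_j$ be the interaction of Lemma~\ref{lem:sum}. Taylor's formula and that lemma yield
\begin{eqnarray*}
E(v_j)&\le&E(U_j)+C\|E'(U_j)\|_*^2+C\|r_j\|_A^2\\
&\le&md-\frac{p-1}{2(p+1)}q_j+Cq_j^{2p/(p+1)}+C\|E'(v_j)\|_*^2.
\end{eqnarray*}
As $q_j\to0$ and $2p/(p+1)>1$, the two terms containing $q_j$ have a nonpositive sum for large $j$. This contradicts the choice of $v_j$.
\end{proof}

\section{Self-similar variables}

In Sections 3--5, $u$ is a global solution as in Theorem~\ref{thm:main}. Put
\[
\tilde t=t+R+1,\qquad\tau=e^s=(\tilde t^2-|x|^2)^{1/2},\qquad y=x/\tau,
\]
so that $u=\tau^{-\alpha}w$. If $\rho$ is the distance from $y$ to $0$ in $\Hn$, then $\tilde t-|x|=e^{s-\rho}$. Thus (\ref{support}) means that $w(s)$ vanishes for $\rho>s$.

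Let $\nabla w$ denote the hyperbolic gradient and let $Y=(I+yy^T)\nabla_y$, so that $|Yw|\le\la y\ra|\nabla w|$. A direct calculation gives $dx\,dt=\tau^{n+1}ds\,d\mu$ and
\[
u_t^2-|\nabla_xu|^2=\tau^{-2-2\alpha}\{(w_s-\alpha w)^2-|\nabla w|^2\},\qquad\nabla_xu=\tau^{-1-\alpha}X,
\]
where $X=Yw+\alpha yw-yw_s$.

We regard $k=g(e^sy)-I\ge0$ as a function of $(s,y)$. By (\ref{g1}) and (\ref{g2}), for $s\ge0$,
\begin{equation}\label{k}
k_s\le0,\qquad|k|\,|y|^j\la y\ra^{2-j}\le Ce^{-js}\quad(j=0,1,2).
\end{equation}
Define $W=(w,w_s)$, with norm $\|W\|_\H^2=\|w\|_A^2+\|w_s\|^2$, and
\[
K=\int kX\cdot X,\qquad\xi=kX\cdot y,\qquad V=w_s+\xi,\qquad\la h,\psi\ra=\int kX\cdot(Y\psi+\alpha y\psi).
\]
Up to a total derivative, the action of (\ref{ivp}) equals
\[
\int e^{2\delta s}\Big\{\frac12\|w_s\|^2-\frac12K-E(w)\Big\}ds.
\]
Hence the equation becomes
\begin{equation}\label{eq}
V_s+2\delta V+Aw+h=|w|^p.
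\end{equation}
When $g=I$, the quantities $K$, $\xi$, $h$ vanish and this is (\ref{dkg}). In general, (\ref{k}) and Schwarz' inequality give
\begin{equation}\label{small}
K\le C\|W\|_\H^2,\qquad\|h\|_*^2\le CK,\qquad\|\xi\|^2\le Ce^{-2s}K.
\end{equation}
We also introduce
\begin{equation}\label{defB}
B=\|W\|_\H^2+K+2\la\xi,w_s\ra=\|w\|_A^2+K+\|V\|^2-\|\xi\|^2.
\end{equation}
Fix $s_0\ge\log(R+1)$ so large that, for $s\ge s_0$, the hyperboloids $\tau=e^s$ are spacelike for $g$ and $B$ is comparable to $\|W\|_\H^2$.

The first lemma controls the only error term in the energy inequality. It uses the concavity method of Levine~\cite{Le74}.

\begin{lem}\label{lem:xi}
For $s\ge s_0$ we have $\int_s^\infty\|\xi\|^2ds'\le Ce^{-s}$.
\end{lem}
\begin{proof}
Let $E_0$ be the conserved energy of $u$ and let $r(t)=\|u(t)\|_{L^2(\R^n)}$. Then
\begin{equation}\label{flat}
(r^2)''=\int_{\R^n}\{(p+3)u_t^2+(p-1)g\nabla_xu\cdot\nabla_xu\}dx-2(p+1)E_0.
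\end{equation}
Where $r>0$, this implies $rr''\ge\frac{p+1}2(r')^2-(p+1)E_0$.

Suppose that $r'$ exceeds $c_1=(4(p+1)|E_0|/(p-1))^{1/2}$ at some time. From then on, $r'$ increases and $rr''\ge\frac{p+3}4(r')^2$. So $r^{-(p-1)/4}$ is positive, concave and strictly decreasing on a half-line, which is impossible. Thus $r'\le c_1$ and $(r^2)'\le C(1+t)$. Integrating (\ref{flat}), we find
\[
\int_0^T\|\nabla_xu\|_{L^2(\R^n)}^2dt\le C(1+T).
\]
Now $\xi=\tau^\alpha k\nabla_xu\cdot x$, and $\tau\le\tilde t\le\tau\la x\ra$ when $\tau\ge1$. By (\ref{g1}),
\[
\int_s^\infty\|\xi\|^2ds'\le C\int_{\tilde t\ge e^s}\tilde t^{\,-2-2\delta}\|\nabla_xu\|_{L^2(\R^n)}^2dt\le Ce^{-s}.\qedhere
\]
\end{proof}

We can now define the energy
\[
\E(s)=\frac12B(s)-\int G(w(s))+\delta\int_s^\infty\|\xi\|^2ds'.
\]

\begin{prop}\label{prop:en}
We have $W\in C([s_0,\infty),\H)$, where $\H=H^1(\Hn)\times L^2(\Hn)$, and
\begin{equation}\label{en}
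\E(s_2)+\delta\int_{s_1}^{s_2}(\|V\|^2+\|w_s\|^2)ds\le\E(s_1),\qquad s_0\le s_1\le s_2.
\end{equation}
\end{prop}
\begin{proof}
By (\ref{class}), $|u|^p\in L^1_{\rm loc}L^2$. Fix a bounded time interval. We approximate the data and the source by smooth functions, solve the linear equation and cut off. This gives smooth $u_j$, supported in $\tilde t-|x|\ge1/2$, such that
\[
(u_j,\partial_tu_j)\to(u,u_t)\ \hbox{ in }C(H^1\times L^2),\qquad(\partial_t^2-\Delta_g)u_j\to|u|^p\ \hbox{ in }L^1L^2.
\]
The relevant parts of the hyperboloids are compact and spacelike. The linear energy estimate therefore shows that $W_j\to W$ in $\H$, locally uniformly in $s$.

For a smooth solution of (\ref{eq}) with right side $f$, we multiply by $w_s$. Since
\[
\la h,w_s\ra=\int kX\cdot(X_s+yw_{ss})=\frac12K'-\frac12\int k_sX\cdot X+\la\xi,w_{ss}\ra,
\]
we obtain
\[
\frac12B'=-2\delta\la V,w_s\ra+\frac12\int k_sX\cdot X+\la f,w_s\ra.
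\]
The second term on the right is nonpositive, and $2\la V,w_s\ra=\|V\|^2+\|w_s\|^2-\|\xi\|^2$.

We integrate in $s$ and let $j\to\infty$. In the original variables, the source term pairs $L^1L^2$ with $L^\infty L^2$. It thus converges to the absolutely convergent integral $\iint|w|^pw_s$. By Fubini's theorem this integral equals $\int G(w(s_2))-\int G(w(s_1))$, and (\ref{en}) follows.
\end{proof}

\section{Nonlinear energy inequalities}

We first show that $\E$ is bounded below and that $B$ cannot tend to infinity.

\begin{lem}\label{lem:lev}
We have $\E(s)\ge0$ for large $s$, and $\liminf_{s\to\infty}B(s)<\infty$.
\end{lem}
\begin{proof}
Fix a large $s_1$ and put
\[
P=\la V,w\ra+2\delta\int_{s_1}^s\la V,w\ra,\qquad N=\|w\|^2+2\delta\int_{s_1}^s\|w\|^2,
\]
\[
J_1=\|V\|^2+2\delta\int_{s_1}^s\|V\|^2,\qquad J_2=\|w_s\|^2+2\delta\int_{s_1}^s\|w_s\|^2.
\]
With $c_0=2\delta\|w(s_1)\|^2$, Schwarz' inequality gives
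\begin{equation}\label{CS}
P^2\le NJ_1,\qquad(N'-c_0)^2\le4NJ_2.
\end{equation}
Pair (\ref{eq}) with $w$ and note that $\la h,w\ra=K+\la\xi,w_s\ra$. By (\ref{defB}),
\begin{eqnarray*}
P'&=&\|w_s\|^2-\|w\|_A^2-K+(p+1)\int G(w)\\
&\ge&\|w_s\|^2+\|V\|^2-\|\xi\|^2+\frac{p-1}2B-(p+1)\E.
\end{eqnarray*}
We have $\|w_s\|^2+\|V\|^2\le CB$ and $\|\xi\|^2\le Ce^{-2s}B$. Using (\ref{en}) and $p+1>2$, we find $\kappa>0$ such that
\[
P'\ge(1+\kappa)(J_1+J_2)+\kappa B-(p+1)\E(s_1).
\]

Suppose that $\E(s_1)<0$ or that $B\to\infty$. Then $P'\ge(1+\kappa)(J_1+J_2)+c$ for large $s$, with $c>0$. Hence $P\to\infty$, and (\ref{CS}) yields
\[
P'\ge(1+\kappa)\frac{P^2}N,\qquad P'\ge(1+\kappa)\frac{P(N'-c_0)}N.
\]
Combining these inequalities, we get for large $s$
\[
(1+\kappa)\frac{N'}N\le\Big(1+\frac{c_0}P\Big)\frac{P'}P\le\Big(1+\frac\kappa2\Big)\frac{P'}P.
\]
Thus $N\le CP^\theta$ with $\theta<1$, and so $P'\ge cP^{2-\theta}$. Then $P$ becomes infinite in finite time, a contradiction.
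\end{proof}

Consequently $\E(s)$ decreases to a limit $\E_\infty\ge0$, and $\int_{s_0}^\infty\|w_s\|^2ds<\infty$.

\begin{lem}\label{lem:short}
For every $M$ there is $\ell\in(0,1]$ such that $B(s_1)\le M$ implies $B\le M+1$ on $[s_1,s_1+\ell]$.
\end{lem}
\begin{proof}
As long as $B\le M+1$ and $s\le s_1+\ell$, we have $\|w(s)-w(s_1)\|\le C_M\ell$. By (\ref{en}) and (\ref{GN}),
\[
\frac12B(s)-\frac12B(s_1)\le\delta\int_{s_1}^s\|\xi\|^2+\int G(w(s))-\int G(w(s_1))\le C_M\ell^\vartheta.
\]
We choose $\ell$ with $C_M\ell^\vartheta<1/2$ and use the continuity of $B$.
\end{proof}

For the rest of this section, $I=[s_1,s_1+\ell]$ is an interval with $\ell\le1$ on which $B\le M$. Constants may depend on $M$ and $\ell$, but not on $s_1$. Fix $0\le\phi_0\in C_0^\infty(0,1)$ with integral $1$, and write
\[
\phi(s)=\ell^{-1}\phi_0\Big(\frac{s-s_1}\ell\Big),\qquad\ov f=\int\phi(s)f(s)\,ds.
\]
Testing (\ref{eq}) with $\phi\psi$, where $\psi\in C(I,H^1)\cap C^1(I,L^2)$, gives
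\begin{equation}\label{test}
\ov{\la Aw+h,\psi\ra}=\ov{\la|w|^p,\psi\ra}+\ov{\la V,\psi_s\ra}+\int(\phi'-2\delta\phi)\la V,\psi\ra\,ds.
\end{equation}

In the variables $(s,y)$ the perturbation lives in a shrinking ball around $y=0$. We show by Widman's hole-filling argument~\cite{Wi71} that little energy stays there.

\begin{lem}\label{lem:hole}
There is $\gamma\in(0,1/2]$, depending only on $n$, $p$ and $g$, such that
\[
\ov K\le C\int_I\|w_s\|^2ds+Ce^{-\gamma s_1}.
\]
\end{lem}
\begin{proof}
Let $S=\int_I\|w_s\|^2ds+e^{-s_1}$, so that $\int_I\|V\|^2ds\le CS$ by (\ref{small}). For $0<r\le1$, take a cutoff $\zeta$ equal to $1$ for $|y|\le r$, supported in $|y|\le2r$, with $|\nabla\zeta|\le C/r$. Let $m_r(s)$ be the mean of $w(s)$ over $\Omega_r=\{r\le|y|\le2r\}$, and set $\psi=\zeta^2(w-m_r)$. By Poincar\'e's inequality and (\ref{GN}),
\[
\|\psi\|_A\le C,\qquad\|\psi\|\le Cr,\qquad\|\psi\|_{p+1}\le Cr^\vartheta,\qquad\|\psi_s\|\le C\|w_s\|.
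\]
So the right side of (\ref{test}) is at most $C(r^\vartheta+S)$.

On the left side, (\ref{k}), the sign of $k$ and Poincar\'e's inequality on $\Omega_r$ give
\begin{eqnarray*}
\la Aw+h,\psi\ra&=&\int(\nabla w\cdot\nabla\psi+kYw\cdot Y\psi)+O(r+e^{-s_1})\\
&\ge&\int_{|y|\le r}|\nabla w|^2-C_1\int_{\Omega_r}|\nabla w|^2-C(r+e^{-s_1}),
\end{eqnarray*}
where $C_1$ depends only on $n$ and $g$. Hence the time average $H(r)$ of $\int_{|y|\le r}|\nabla w|^2$ satisfies
\[
H(r)\le\frac{C_1}{1+C_1}H(2r)+C(r^\vartheta+S).
\]
Iteration yields $H(r)\le C(r^{2\gamma}+S)$ for a small $\gamma>0$.

Now take $r=e^{-s_1/2}$. For $|y|\ge r$ we have $|k|\la y\ra^2\le Ce^{-s_1}$ by (\ref{g1}). For $|y|\le r$ we have $|X|^2\le C|\nabla w|^2+Cr^2(w^2+w_s^2)$. Therefore $\ov K\le CH(r)+Ce^{-s_1}$, and the lemma follows.
\end{proof}

Define $\omega(s)=e^{-\gamma s}$ if $g\ne I$, and $\omega(s)=0$ if $g=I$. The following proposition compares $w$ with its time average.

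\begin{prop}\label{prop:avg}
Let $v=\ov w$ and $D^2=\int_I\|w_s\|^2ds+\omega(s_1)$. Then
\begin{equation}\label{avg}
\sup_I\|w-v\|\le D,\qquad\|E'(v)\|_*\le CD,\qquad|\ov\E-E(v)|\le CD^2.
\end{equation}
\end{prop}
\begin{proof}
The first estimate is clear. By Lemma~\ref{lem:hole} and (\ref{small}),
\begin{equation}\label{errs}
\ov K+\ov{\|h\|_*^2}+\int_I(\|V\|^2+\|\xi\|^2)ds\le CD^2.
\end{equation}
Put $z=w-v$ and use (\ref{test}) with $\psi=z$. Since $\ov z=0$ and $z_s=w_s$,
\[
\ov{\|z\|_A^2}\le\ov{\la|w|^p-|v|^p,z\ra}+CD\Big(\ov{\|z\|_A^2}\Big)^{1/2}+CD^2.
\]
By H\"older's inequality and (\ref{GN}),
\[
\la|w|^p-|v|^p,z\ra\le C\|z\|_{p+1}^2\le\frac12\|z\|_A^2+CD^2.
\]
We conclude that $\ov{\|z\|_A^2}\le CD^2$.

Averaging (\ref{eq}) gives
\[
E'(v)=\ov{|w|^p-|v|^p}-\ov h+\int(\phi'-2\delta\phi)V\,ds,
\]
and each term has norm $\|\cdot\|_*$ at most $CD$.

Finally, $E(w)=E(v)+\la E'(v),z\ra+O(\|z\|_A^2)$, and the linear term has average zero. Also $|\ov\E-\ov{E(w)}|\le CD^2$ by (\ref{defB}), (\ref{errs}) and Lemma~\ref{lem:xi}. This proves the last estimate.
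\end{proof}

\section{Iteration argument}

The first step is to bound the whole trajectory.

\begin{lem}\label{lem:bdd}
The function $B$ is bounded on $[s_0,\infty)$.
\end{lem}
\begin{proof}
Let $s_j\to\infty$ be any sequence along which $B$ is bounded. By Lemma~\ref{lem:short}, we can apply Proposition~\ref{prop:avg} on $[s_j,s_j+\ell]$ with a fixed $\ell$. The corresponding numbers $D$ tend to zero. So the averages $v_j$ are bounded in $H^1$ and satisfy
\[
\|E'(v_j)\|_*\to0,\qquad E(v_j)\to\E_\infty,\qquad\|w(s_j)-v_j\|_{p+1}\to0.
\]
Since $E(v)-\frac12\la E'(v),v\ra=\frac{p-1}2\int G(v)$, it follows that $\int G(w(s_j))\to\frac2{p-1}\E_\infty$. By the definition of $\E$,
\[
B(s_j)\to\frac{2(p+1)}{p-1}\E_\infty.
\]
Thus the continuous function $B$ has at most one finite limit point as $s\to\infty$. It has one by Lemma~\ref{lem:lev}. If $B$ were unbounded, the intermediate value theorem would produce others.
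\end{proof}

We also need a coercivity estimate. Let $v_*$ be a critical point of $E$ and let $B\le M$. By (\ref{defB}) and (\ref{small}), $\E\ge\frac12\|w_s\|^2+E(w)-C\omega(s)$. By Taylor's formula and (\ref{GN}),
\[
E(w)-E(v_*)\ge\frac12\|w-v_*\|_A^2-C\|w-v_*\|_{p+1}^2\ge\frac14\|w-v_*\|_A^2-C\|w-v_*\|^2.
\]
Consequently,
\begin{equation}\label{coer}
\frac14\|W-(v_*,0)\|_\H^2\le\E-E(v_*)+C\|w-v_*\|^2+C\omega(s).
\end{equation}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
For large integers $j$, let $v_j$ and $D_j$ be given by Proposition~\ref{prop:avg} on $[j,j+1]$, and put $e_j=\E(j)-\E_\infty\ge0$. Since $D_j\to0$, Proposition~\ref{prop:loj} applies to $v_j$ with $c=\E_\infty$. As $\E$ is nonincreasing,
\[
e_{j+1}\le\ov\E-\E_\infty\le E(v_j)-\E_\infty+CD_j^2\le CD_j^2.
\]
By (\ref{en}), $D_j^2\le\delta^{-1}(e_j-e_{j+1})+\omega(j)$. We arrive at the difference inequality
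\begin{equation}\label{diff}
e_{j+1}\le\theta e_j+C\omega(j),\qquad\hbox{with }\theta<1.
\end{equation}
Hence $e_j+D_j^2\le Ce^{-2\eta j}$ for some $\eta\in(0,\gamma/2]$.

In particular $\int_s^\infty\|w_s\|\le Ce^{-\eta s}$. So there is $w_\infty\in L^2$ with $\|w(s)-w_\infty\|\le Ce^{-\eta s}$. The $v_j$ are bounded in $H^1$, so they converge to $w_\infty$ in $L^{p+1}$ by (\ref{GN}). Since $Av_j=|v_j|^p+E'(v_j)$, they converge in $H^1$ as well. Therefore
\[
E'(w_\infty)=0,\qquad E(w_\infty)=\E_\infty,
\]
and $w_\infty$ is $0$ or some $Q_a$. Estimate (\ref{conv}) follows from (\ref{coer}) with $v_*=w_\infty$.

Finally,
\[
\lambda^\alpha u(\lambda\tilde t-R-1,\lambda x)=\tau^{-\alpha}w(s+\log\lambda,y)\to\tau^{-\alpha}w_\infty(y)
\]
in $L^2_{\rm loc}$ of the cone. A time translation by $(R+1)/\lambda$ does not change this limit.
\end{proof}

\begin{rem}\label{rem:abs}
When $g=I$, Sections 4 and 5 use only (\ref{dkg}), the continuity of $W$ in $\H$, and (\ref{en}). They apply to every solution on $\Hn$ with these properties, and their constants depend only on $n$, $p$, $M$ and $\ell$ in Proposition~\ref{prop:avg} and in (\ref{coer}).
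\end{rem}

\section{Threshold solutions}

In this section $g=I$ and $3\le n\le6$, so that $\E=\frac12\|w_s\|^2+E(w)$.

We first recall the local theory. Define $q$ by $1/q=n/2-1-n/(2p)$. Under our assumptions $\max\{2,p\}<q<\infty$, and $(q,2p)$ is a wave admissible pair. The local Strichartz estimates (see \cite{Kap90,Ta01}) state that, on a unit time interval,
\[
\sup\|(z,z_s)\|_\H+\|z\|_{L^qL^{2p}}+\|z\|_{L^{\bar p}L^{\bar p}}\le C\|(z,z_s)(0)\|_\H+C\|z_{ss}+2\delta z_s+Az\|_{L^1L^2}.
\]
The corresponding estimates hold for (\ref{ivp}).

Since $q>p$, the contraction principle gives a unique maximal solution of (\ref{dkg}) in $C\H\cap L^p_{\rm loc}L^{2p}$ for all data in $\H$. It satisfies (\ref{en}), propagates with unit speed, depends locally Lipschitz continuously on the data, and is global if it is bounded in $\H$. If two solutions $w,\tilde w$ are bounded by $M$ in $\H$ on $[s,s+1]$, then on this interval
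\begin{equation}\label{lip}
\|w-\tilde w\|_{L^pL^{2p}}+\|w-\tilde w\|_{L^{\bar p}L^{\bar p}}\le C_M\|W(s)-\tilde W(s)\|_\H.
\end{equation}

On compact subsets of the cone, flat and hyperbolic slices may be exchanged. Indeed, a free wave of finite energy has locally finite energy and Strichartz norms with respect to both families of slices. By Duhamel's formula and Minkowski's inequality, the same holds for waves with a source in $L^1L^2$ of either family. So the two notions of solution agree, and traces on slices of one family depend locally Lipschitz continuously on data given on the other. We will use the following fact: within $\{\tilde t-|x|\ge1\}$, the slice $\tilde t=e^{2s_1}$ lies between the hyperboloids $s=s_1$ and $s=2s_1$, for $s_1>0$.

Following Payne \& Sattinger~\cite{PS75}, let
\[
\P_-=\{\E<d,\ \|w\|_A<\|Q\|_A\},\qquad\P_+=\{\E<d,\ \|w\|_A>\|Q\|_A\}.
\]
By Lemma~\ref{lem:Q}(i), $E(w)\ge d$ if $\|w\|_A=\|Q\|_A$, and $E(w)\ge0$ if $\|w\|_A\le\|Q\|_A$. So the open sets $\P_\pm$ are forward invariant, their union is $\{\E<d\}$, and $\P_-$ is bounded. By Remark~\ref{rem:abs}, solutions in $\P_-$ are global and tend to $0$. Solutions in $\P_+$ blow up, because they can converge neither to $0$ nor to $(Q_a,0)$.

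Write $W_*=(Q,0)$.

\begin{lem}\label{lem:stab}
For every $\eta>0$ there is $\eta'>0$ with the following property. If $\|W(0)-W_*\|_\H\le\eta'$ and $\E\ge d$ throughout the lifespan, then the solution is global and $\|W(s)-W_*\|_\H\le\eta$ for all $s\ge0$.
\end{lem}
\begin{proof}
We may assume that (\ref{loj}) holds with $c=d$ in the ball of radius $\eta$ around $Q$. Let $[0,s^*)$ be the maximal interval on which $\|W-W_*\|_\H<\eta$, and put $e_j=\E(j)-d\ge0$. Then $e_0\le C\eta'^2$.

The proof of (\ref{diff}) gives $e_j\le\theta^je_0$ for $j<s^*$. By (\ref{en}),
\[
\int_0^{s^*}\|w_s\|ds\le C\sum_{j<s^*}e_j^{1/2}\le C\eta'.
\]
Now (\ref{coer}) with $v_*=Q$ shows that $\|W-W_*\|_\H\le C\eta'$ on $[0,s^*)$. If $C\eta'<\eta$, then $s^*=\infty$.
\end{proof}

Since $Q$ is a minimizer, $L\ge0$ on $\{z:\int Q^pz=0\}$. On the other hand $\la LQ,Q\ra<0$. So the negative spectrum of $L$ is one simple eigenvalue, which we write as $-\nu(\nu+2\delta)$ with $\nu>0$. Its normalized eigenfunction $\chi$ can be chosen with $\int Q^p\chi>0$. Set
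\[
\Lambda(z,z_s)=\la z_s+(\nu+2\delta)z,\chi\ra.
\]

\begin{lem}\label{lem:cone}
For every $\epsilon>0$ there is $\eta>0$ with the following property. If two solutions stay within distance $\eta$ of $W_*$ for all $s\ge0$, then their difference $Z=(z,z_s)$ satisfies $|\Lambda Z(0)|\le\epsilon\|Z(0)\|_\H$.
\end{lem}
\begin{proof}
We have $z_{ss}+2\delta z_s+Lz=f$. By the mean value theorem, H\"older's inequality and (\ref{lip}),
\[
\|f\|_{L^1([s,s+1],L^2)}\le\epsilon_1\|Z(s)\|_\H,
\]
where $\epsilon_1\to0$ as $\eta\to0$. Let $S=\sup_{s\ge0}e^{-\nu s/2}\|Z(s)\|_\H$, which is finite. Since $(\Lambda Z)'=\nu\Lambda Z+\la f,\chi\ra$ and $Z$ is bounded,
\[
|\Lambda Z(s)|=\Big|\int_s^\infty e^{\nu(s-s')}\la f,\chi\ra ds'\Big|\le C\epsilon_1Se^{\nu s/2}.
\]

The space $\H$ is the direct sum of $\ker\Lambda$ and the line through $(\chi,\nu\chi)$, and both are invariant under the linear flow. On $\ker\Lambda$ this flow grows at most linearly. Indeed, the component along $\chi$ decays, and on $\chi^\perp$ the quantity $\|z_s\|^2+\la Lz,z\ra$ is nonnegative and nonincreasing. Duhamel's formula therefore gives $S\le C\|Z(0)\|_\H+C\epsilon_1S$. For small $\epsilon_1$ we obtain $S\le C\|Z(0)\|_\H$, and the lemma follows.
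\end{proof}

\begin{prop}\label{prop:graph}
There are $Z_0\in C_0^\infty(\Hn)^2$, numbers $\eta_0,\theta_0>0$, and a Lipschitz function $\theta^*$ on $\{\|W_0-W_*\|_\H<\eta_0\}$ with values in $(-\theta_0,\theta_0)$, such that the solution of (\ref{dkg}) with data $W_0+\theta Z_0$

(a) tends to $0$ if $-\theta_0\le\theta<\theta^*(W_0)$;

(b) tends to some $(Q_a,0)$ if $\theta=\theta^*(W_0)$;

(c) blows up if $\theta^*(W_0)<\theta\le\theta_0$.
\end{prop}
\begin{proof}
The pair $(z_0,z_1)=(\chi,\nu\chi)$ satisfies
\[
\|z_1\|^2+\la Lz_0,z_0\ra<0,\qquad\la AQ,z_0\ra>0,\qquad\Lambda(z_0,z_1)>0.
\]
Choose $Z_0=(z_0,z_1)\in C_0^\infty(\Hn)^2$ with the same three properties. By the first two, $W_*\pm\theta Z_0\in\P_\pm$ for small $\theta>0$.

Take $\eta<\|Q\|_A$ from Lemma~\ref{lem:cone} with $\epsilon=\Lambda Z_0/(2\|Z_0\|_\H)$, and then $\eta'$ from Lemma~\ref{lem:stab}. Choose $\theta_0$ and then $\eta_0$ so small that, for $\|W_0-W_*\|_\H<\eta_0$, the segment $W_0+[-\theta_0,\theta_0]Z_0$ lies within distance $\eta'$ of $W_*$, and $W_0\pm\theta_0Z_0\in\P_\pm$.

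Let $\Sigma_\pm$ be the set of $\theta\in[-\theta_0,\theta_0]$ for which the solution enters $\P_\pm$. These sets are disjoint and relatively open, and $\pm\theta_0\in\Sigma_\pm$. So some $\theta$ belongs to neither. For any such $\theta$ we have $\E\ge d$ throughout the lifespan. By Lemma~\ref{lem:stab} the solution stays within distance $\eta$ of $W_*$, and by Remark~\ref{rem:abs} it tends to some $(Q_a,0)$.

Lemma~\ref{lem:cone} shows that there is only one such value $\theta^*$. Applied to two different $W_0$, it also shows that $\theta^*$ is Lipschitz. By connectedness, $\Sigma_-=[-\theta_0,\theta^*)$ and $\Sigma_+=(\theta^*,\theta_0]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thr}]
(i) Since $\alpha\bar p=n+1$, we have $|u|^{\bar p}dx\,dt=|w|^{\bar p}ds\,d\mu$. By (\ref{conv}) and (\ref{lip}),
\[
w-w_\infty\in L^{\bar p}([s_0,\infty)\times\Hn).
\]
The part of the support of $u$ below the hyperboloid $s=s_0$ is compact, and $u\in L^{\bar p}$ there by the Strichartz estimate. Hence $u\in L^{\bar p}$ exactly when $w_\infty=0$.

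If $u$ is dispersive, then $W(s_1)\in\P_-$ for a large $s_1$. Solutions with nearby data in $X_R$ exist up to $\tilde t=e^{2s_1}$ and also satisfy $W(s_1)\in\P_-$. So they are global and dispersive.

(ii) Apply Proposition~\ref{prop:graph}(b) with a compactly supported $W_0$. After an isometry of $\Hn$, we get a global solution of (\ref{dkg}) with compactly supported data which tends to the given $(Q_a,0)$. Translate $s$ so that it starts at a time $s_1>0$ with support in $\{\rho\le s_1\}$. It then stays supported in $\{\rho\le s\}$. Choose $R+1=e^{2s_1}$. The function $u=\tau^{-\alpha}w$, extended by zero, is a solution of (\ref{ivp}) for $t\ge0$ with data in $X_R$.

(iii) Transport Proposition~\ref{prop:graph} to $(Q_a,0)=\lim W(s)$ by an isometry. Fix $s_1$ so large that $W(s_1)$ lies in the domain of $\theta^*$ and that $Z_0$ is supported in $\{\rho\le s_1\}$. Then $\theta^*(W(s_1))=0$. For nearby data in $X_R$ the solution exists up to the time $t_1$ at which $\tilde t=e^{2s_1}$. The function $\Theta=-\theta^*(W(s_1))$ has the stated properties.

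For small $\theta$, the solution of (\ref{dkg}) with data $W(s_1)+\theta Z_0$ at $s=s_1$ exists on $[s_1,2s_1]$. Its trace on the slice $t=t_1$ tends to that of $u$ as $\theta\to0$. Solve (\ref{ivp}) backward from this trace. For small $\theta$ we reach $t=0$ and obtain data in $X_{R'}$, with $R'=R+2t_1$, which tend to $(u_0,u_1)$ as $\theta\to0$. By uniqueness and Proposition~\ref{prop:graph}, they are dispersive for $\theta<0$ and blow up for $\theta>0$.

(iv) In three dimensions the fundamental solution is positive. So the solution $u_\e$ is the increasing limit of the Picard iterates, and it lies below every nonnegative supersolution of the integral equation.

Suppose that $u_{\e'}$ is global and $\e<\e'$. Then $(\e/\e')u_{\e'}$ is a supersolution for the data $(0,\e u_1)$. Hence $u_\e$ is global and $0\le u_\e\le(\e/\e')u_{\e'}$. Its limit satisfies $\|w_\infty\|_{p+1}\le(\e/\e')\|Q\|_{p+1}$, so $w_\infty=0$ by Theorem~\ref{thm:main}.

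Let $\e^*$ be the supremum of the $\e$ for which $u_\e$ is global. It is positive by (i), applied to the zero data. The function $F(t)=\int_{\R^3}u_\e dx$ satisfies
\[
F''\ge c(t+R)^{-3(p-1)}F^p,\qquad F(0)=0,\qquad F'(0)=\e\int_{\R^3}u_1dx.
\]
For large $\e$ it becomes infinite before $t=1$, so $\e^*<\infty$. Finally, $u_{\e^*}$ is not dispersive, by the openness in (i).
\end{proof}

\end{document}
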